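\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\jb}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Superdiffusive Transport on Tilings]{Superdiffusive Transport on the Penrose and Ammann--Beenker Tilings}
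\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the Schr\"odinger evolution generated by the graph Laplacian of a Penrose or Ammann--Beenker tiling. For every such tiling and every initial site, we show that the lower transport exponent of order $p$ is at least $\frac45-\frac{2}{5p}$. In particular, the mean square displacement exceeds $t^{6/5-\eps}$ at all large times, so that transport is superdiffusive. We also show that the spectrum has lower box counting dimension at least $\frac35$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the graph Laplacian
$$
[H\psi](x)=\sum_{y\sim x}\big(\psi(x)-\psi(y)\big)
$$
of a Penrose rhombus tiling or an Ammann--Beenker tiling. In the \emph{vertex model}, the graph is formed by the vertices and edges of the tiling. In the \emph{tile model}, the sites are the centers of the tiles, and two tiles are neighbors if they share an edge. These are the standard models of a two-dimensional quasicrystal; see \cite{BaG13, DEFM} for background.

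Given a site $x$ and $p>0$, put
$$
\langle|X|^p\rangle(t)=\sum_y|y-x|^p\,|\langle\delta_y,e^{-itH}\delta_x\rangle|^2,\qquad
\beta^-(p)=\liminf_{t\to\infty}\frac{\log\langle|X|^p\rangle(t)}{p\log t}.
$$
The exponent $\beta^-(2)$ equals $1$ for ballistic motion and $\frac12$ for diffusion. Transport is called superdiffusive if $\beta^-(2)>\frac12$.

Simulations have suggested for more than thirty years that these tilings carry superdiffusive transport. Passaro, Sire, and Benza \cite{PSB92} found anomalous exponents on the Ammann--Beenker tiling, for a family of Hamiltonians that includes the Laplacian. Vidal, Destainville, and Mosseri \cite{VDM03} reported the exponents $0.71$ for the Penrose tiling and $0.77$ for the Ammann--Beenker tiling. On the other hand, states at many individual energies appear to be subdiffusive \cite{TOM}.

On the rigorous side, transport in one-dimensional quasicrystals is well understood thanks to the trace map \cite{DGY16, DT07}, but this tool is not available in the plane. For the tilings above, it is known that there are finitely supported eigenfunctions, and hence jumps in the integrated density of states \cite{DEFM, KLS03, KS86}. The random walk on the Penrose tile graph satisfies an invariance principle \cite{BT14, T10}. Ballistic transport has been proved at high energies for smooth quasi-periodic potentials \cite{KLSS, KPS}, and on long time intervals by means of approximate Bloch waves \cite{BG, DGS}. In the quasi-periodic setting, the latter results rely on the smoothness of the coefficients, whereas the coefficients coming from a tiling are discontinuous. We are not aware of any earlier proof of faster than diffusive spreading on these tilings.

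Our main result establishes such spreading, with no average over time or over the tiling.

\begin{theorem}\label{t.main}
For every $\eps>0$ there is $t_0$ such that for every Penrose or Ammann--Beenker tiling, in either model, for every site $x$ and every $t\ge t_0$,
\begin{equation}\label{e.main}
\sum_{|y-x|\ge t^{4/5-\eps}}|\langle\delta_y,e^{-itH}\delta_x\rangle|^2\ge t^{-2/5-\eps}.
\end{equation}
Consequently, $\beta^-(p)\ge\frac45-\frac2{5p}$ for every $p>0$. In particular, $\beta^-(2)\ge\frac35$.
\end{theorem}

\begin{remark}
(a) Every tile has four neighbors. Hence, in the tile model, the theorem applies equally to the pure hopping Hamiltonian $4-H$. The pure hopping Hamiltonian of the vertex model, which is used in many of the simulations, is not covered.

(b) The fast part of the wave packet comes from the bottom of the spectrum. Thus there is no conflict with slower transport at other energies.

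(c) Waves of small wave number $\kappa$ carry a fraction $\kappa^2$ of the mass and move with speed $\kappa$. If they propagate freely up to time $\kappa^{-4}$, they give exactly a diffusive lower bound. We follow them almost up to time $\kappa^{-5}$. This uses both the polygonal shape of the discontinuities and the quadratic irrationality underlying the tiling.
\end{remark}

The same construction shows that the spectrum cannot be too thin.

\begin{theorem}\label{t.box}
In each of these models, the lower box counting dimension of $\sigma(H)$ is at least $\frac35$.
\end{theorem}

We do not determine the exact exponents, and we have no reason to think that $\frac35$ is optimal.

\begin{quest}
Can the long waves be followed up to time $\kappa^{-N}$ for every $N$? This would give $\beta^-(p)=1$ for every $p>0$.
\end{quest}

Several ingredients of the proof are classical: Tartar's oscillating test functions (see \cite{JKO94}), the compactness method of Avellaneda and Lin \cite{AL87}, a Birman--Schwinger reduction, and the Combes--Thomas estimate \cite{CT73}. Approximate Bloch waves were used to prove transport in \cite{BG, DGS}, and the removal of resonant momenta is familiar from \cite{DGS, KLSS, KPS}. What allows us to treat tilings is the Fourier decay estimate in Lemma~\ref{l.decay}, together with the arithmetic estimates in Lemma~\ref{l.count}.

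\section{The Structure and Coding of the Graphs}

Let $\alpha$ be a real quadratic irrational and $K=\Q(\alpha)$. We write $a^*$ for the Galois conjugate of $a\in K$. In any fixed finitely generated subgroup of $K$, the norms have a common denominator, and hence
\begin{equation}\label{e.norm}
|a|\,|a^*|\gtrsim1\qquad(a\ne0).
\end{equation}
Fix a partition of $[0,1]^2$ into finitely many polygons with vertices in $K^2$, and let $v_1,\dots,v_I\in K^2$ be the directions of their sides. A function on $\T^2$ is \emph{polygonal} if it is constant on the interior of each polygon. A phase $\theta\in\T^2$ is \emph{regular} if no point $\theta+\alpha n$, $n\in\Z^2$, lies on a side.

Let $\mathcal V=\Z^2\times\{1,\dots,J\}$. We say that $(n,j)$ lies in the cell $n$. Let $e=(i,j,h)$ run through all triples with $1\le i,j\le J$, $h\in\Z^2$, and $|h|\le R$, where $R\ge1$. We write $h_e=h$ and
$$
\nabla u(n,e)=u(n+h,j)-u(n,i).
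$$

\begin{defi}
A \emph{polygonal family} is given by polygonal functions $\mu_j\in\{0,1\}$, with $\mu_1\equiv1$, and $c_e\ge0$. For regular $\theta$, the vertex set is $V_\theta=\{(n,j):\mu_j(\theta+\alpha n)=1\}$, and the edge $(n,e)$ has weight $c_e(\theta+\alpha n)$. We require that edges of positive weight have both ends in $V_\theta$, and that any two vertices in equal or adjacent cells are joined by a path of such edges of uniformly bounded length. The operator $H_\theta$ on $\ell^2(V_\theta)$ is defined by the form $\sum_{n,e}c_e(\theta+\alpha n)|\nabla u(n,e)|^2$.
\end{defi}

We will prove the following statement, in which distances are measured between cells.

\begin{theorem}\label{t.general}
For every polygonal family, \eqref{e.main} holds with $t_0$ independent of the regular phase $\theta$ and of $x\in V_\theta$. Moreover, $\sigma(H_\theta)$ has lower box counting dimension at least $\frac35$.
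\end{theorem}

\begin{proof}[Deduction of Theorems~\ref{t.main} and \ref{t.box}]
We use the multigrid construction of de Bruijn \cite{dB81} and Beenker \cite{B82}; see also \cite{BaG13}. In suitable linear coordinates, the grid consists of the lines on which one of the following functions of $y\in\R^2$ is an integer. For the Penrose tiling, $\alpha=(\sqrt5-1)/2$ and the functions are
$$
y_1,\quad y_2,\quad \alpha y_1-y_2+\theta_1,\quad \alpha y_2-y_1+\theta_2,\quad -\alpha(y_1+y_2)-\theta_1-\theta_2.
$$
For the Ammann--Beenker tiling, $\alpha=1/\sqrt2$ and they are
$$
y_1,\quad y_2,\quad\alpha(y_1+y_2)+\theta_1+\theta_2,\quad\alpha(y_1-y_2)+\theta_1-\theta_2.
$$
If no three lines meet, the dual of the grid is a tiling of the required kind. Its tiles correspond to the crossings and its vertices to the meshes. Up to a bounded error, their positions are given by an invertible linear function of $y$.

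Assign each crossing and each mesh to the square $n+[0,1)^2$ containing it. Each square receives at least one and boundedly many of each. Translating $y$ by $n$ replaces $\theta$ by $\theta+\alpha n$. The combinatorial type of the grid near the unit square changes only when three lines meet, and each such event is a nontrivial affine equation in $\theta$ with coefficients in $K$. If we number the objects in a square according to the combinatorial type, both models become polygonal families. The connectivity condition holds because the sides of the squares belong to the grid.

Finally, all Penrose tilings have the same finite patches, and so do all Ammann--Beenker tilings. By Weyl's criterion, the spectrum therefore does not depend on the tiling. By the power series of the exponential, the patch of radius $t^2$ around $x$ determines $e^{-itH}\delta_x$ up to an error $O(e^{-t})$. Thus both theorems pass from regular phases to all tilings.
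\end{proof}

From now on we fix a polygonal family. All phases are regular.

\begin{lemma}\label{l.patch}
For every $\theta$ and $r\ge1$, the set of $\theta'$ whose graph agrees with that of $\theta$ in all cells $|n|\le r$ has measure $\gtrsim r^{-2}$.
\end{lemma}

\begin{proof}
Translate the sides of the polygons by $-\alpha n$ modulo $\Z^2$, for $|n|\le r$, and extend them to lines. These lines cut $[0,1]^2$ into convex pieces, and the set in question contains almost all of one piece. The coordinates of the vertices of the pieces lie in a fixed finitely generated subgroup of $K$ and have conjugates $O(r)$. By \eqref{e.norm}, three non-collinear vertices span an area $\gtrsim r^{-2}$.
\end{proof}

It is convenient to work on the fixed set $\mathcal V$. Attach each $(n,j)\notin V_\theta$ to $(n,1)$ by an edge of weight one. We still denote the weights by $c$, and we put $L=L_\theta=\nabla^*c\nabla$ on $\ell^2(\mathcal V)$. Connectivity gives
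\begin{equation}\label{e.ell}
\langle Lu,u\rangle\asymp\|\nabla u\|^2.
\end{equation}
If $Lu$ vanishes off $V_\theta$, then $u(n,j)=u(n,1)$ at the added vertices, and $Lu=H_\theta u$ on $V_\theta$. We write $\mu$ for multiplication by the indicator of $V_\theta$, and $\bar\mu=\sum_j\int\mu_j$.

Throughout, $\kappa>0$ is small, $\jb y=1+|y|$, and $B_r(n)$ is the box of cells of radius $r$ around $n$. Implicit constants never depend on $\kappa$ or $\theta$. We write
$$
a\la b\quad\text{if}\quad a\le C_\delta\kappa^{-\delta}b\ \text{ for every }\delta>0.
$$
We use repeatedly that averages of a Riemann integrable function of $\theta+\alpha n$ over large boxes converge to its integral, uniformly in $\theta$.

\section{Homogenization and Bounds for the Green Function}

\begin{lemma}\label{l.hom}
There is a positive definite matrix $A$ with the following property. Let $\Omega\subseteq\R^2$ be open, let $r\to\infty$ along a sequence, and let the phase depend arbitrarily on $r$. Suppose that $\|\nabla u_r\|+r^{-1}\|u_r\|+r\|Lu_r\|\le C$, the norms being taken over the cells in $r\Omega$. Then, along a subsequence, $u_r(\lfloor ry\rfloor,j)$ converges in $L^2_{\rm loc}(\Omega)$ to a function $U$ that is independent of $j$ and satisfies $\|U\|_{H^1}\lesssim C$. Moreover, $r^2\sum_j(Lu_r)(\lfloor ry\rfloor,j)$ converges weakly in $L^2_{\rm loc}$ to $-\operatorname{div}A\nabla U$.
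\end{lemma}

\begin{proof}
For $\chi\in L^2(\T^2;\R^J)$, put $(\nabla\chi)_e(\theta)=\chi_j(\theta+\alpha h)-\chi_i(\theta)$, and define
$$
Q(\xi)=\xi\cdot A\xi=\inf_\chi\sum_e\int c_e\,\big(\xi\cdot h_e+(\nabla\chi)_e\big)^2\,d\theta.
$$
By connectivity, the right-hand side controls the same expression without $c_e$. Jensen's inequality then gives $Q(\xi)\gtrsim|\xi|^2$. The infimum is attained in the closure of the gradients. The corresponding flux $\sigma$ satisfies $\nabla^*\sigma=0$ and $\sum_eh_e\int\sigma_e=A\xi$, and its Fej\'er means have the same two properties. So, given $\xi$ and $\delta>0$, there are trigonometric polynomials $\chi$ and $\sigma$ such that $\sigma$ has these properties and
\begin{equation}\label{e.corr}
\|c(\xi\cdot h+\nabla\chi)-\sigma\|_{L^2(\T^2)}\le\delta.
\end{equation}

The convergence to $U$ follows from the Kolmogorov--Riesz theorem. We may assume that $r\sum_eh_e(c\nabla u_r)(\lfloor ry\rfloor,e)$ has a weak limit $q$. Testing $Lu_r$ against $\phi(n/r)$, with $\phi\in C_c^\infty(\Omega)$, shows that its rescaled limit is $-\operatorname{div}q$. To identify $q$, evaluate $\chi$ and $\sigma$ at $\theta+\alpha n$ and consider
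$$
I_r=r^{-1}\sum_{n,e}\phi(n/r)\,c\nabla u_r\,(\xi\cdot h_e+\nabla\chi).
$$
The part containing $\chi$ equals $r^{-1}\sum\phi\chi\,Lu_r+O(r^{-1})=O(r^{-1})$. Hence $I_r\to\int\phi\,q\cdot\xi$. On the other hand, by \eqref{e.corr}, $I_r$ differs by $O(\delta)$ from $r^{-1}\sum\phi\,\sigma\nabla u_r$ for large $r$. Since $\sum\sigma\nabla(\phi u_r)=0$ and $u_r$ converges strongly, this last sum tends to $-\int U\,\nabla\phi\cdot A\xi$. Letting $\delta\to0$ gives $q=A\nabla U$.
\end{proof}

The Poincar\'e inequality, applied to averages over dyadic boxes, gives
\begin{equation}\label{e.sob}
|u(n,j)|\lesssim r^{-1}\|u\|_{B_r(n)}+\log(2r)\,\|\nabla u\|_{B_r(n)}\qquad(r\ge1).
\end{equation}
Put $\D u=(\nabla u,\kappa u)$, regarded as a vector-valued function of the cell.

\begin{lemma}\label{l.reg}
For $1\le r\le\kappa^{-1}$, we have $|\D u(n)|\la r^{-1}\|\D u\|_{B_r(n)}+\|Lu\|_{B_r(n)}$.
\end{lemma}

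\begin{proof}
The component $\kappa u$ is covered by \eqref{e.sob}. Take $n=0$ and put $\mathcal E(r)=\|\nabla u\|^2_{B_r}$. We claim that for every $\delta>0$ there are $\vartheta\in(0,1)$ and $C$ such that
\begin{equation}\label{e.step}
\mathcal E(\vartheta r)\le\vartheta^{2-\delta}\big(\mathcal E(r)+Cr^2\|Lu\|_{B_r}^2\big)\qquad(r\ge C).
\end{equation}
Suppose that this fails for a given small $\vartheta$ and every $C$. We obtain a sequence with $r\to\infty$, $\mathcal E(r)\le1$, $r\|Lu\|_{B_r}\to0$, and $\mathcal E(\vartheta r)\ge\vartheta^{2-\delta}$. After subtracting constants, Lemma~\ref{l.hom} yields a limit with $\operatorname{div}A\nabla U=0$ and $\|U\|_{H^1}\lesssim1$. Applying \eqref{e.ell} to a cutoff of $u-U(0)$ gives the Caccioppoli inequality, and therefore
$$
\limsup\mathcal E(\vartheta r)\lesssim\vartheta^{-2}\int_{|y|\le8\vartheta}|U-U(0)|^2\lesssim\vartheta^2.
$$
This is a contradiction if $\vartheta$ is small. Iterating \eqref{e.step} down to scale $C$, we obtain $|\nabla u(0)|^2\lesssim r^{\delta-2}(\mathcal E(r)+r^2\|Lu\|^2_{B_r})$.
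\end{proof}

Fix a smooth even function $0\le s\le1$ on $\R^2$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Define $S:\ell^2(\Z^2)\to\ell^2(\mathcal V)$ by applying the Fourier multiplier $s(k/\kappa)$, $k\in[-\pi,\pi)^2$, and placing the result in the component $j=1$. Its kernel is $\kappa^2\check s(\kappa(n-n'))$. By \eqref{e.ell}, the form of $L+\kappa^2SS^*$ is comparable to $\|\D u\|^2$. Hence there is $\lambda_*>0$ such that for complex $|\lambda|\le\lambda_*$,
\begin{equation}\label{e.coer}
\operatorname{Re}\langle(L-\kappa^2\lambda\mu+\kappa^2SS^*)u,u\rangle\gtrsim\|\D u\|^2.
\end{equation}
We may also assume that $\bar\mu\lambda_*\le\frac12$ and that $Q(\xi)\ge2\bar\mu\lambda_*$ for $|\xi|\ge\frac12$. Define
$$
G=(L-\kappa^2\lambda\mu+\kappa^2SS^*)^{-1},\qquad\Gamma=\D G\D^*,\qquad F=\kappa^2S^*GS.
$$
The reason for introducing $F$ is the identity
\begin{equation}\label{e.BS}
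(L-\kappa^2\lambda\mu)\,\kappa^2GS\varphi=\kappa^2S(1-F)\varphi.
\end{equation}
The next lemma shows in particular that these operators, and \eqref{e.BS}, extend to bounded functions.

\begin{lemma}\label{l.kernel}
The following bounds hold uniformly for $|\lambda|\le\lambda_*$.

{\rm (a)} For every $N$, $|\Gamma(n,n')|+\kappa^{-2}|F(n,n')|\lesssim\jb{\kappa(n-n')}^{-N}$.

{\rm (b)} The function $\gamma(n)=\sup_\theta|\Gamma_\theta(0,n)|$ satisfies $\|\gamma\|_{\ell^1}\la1$.
\end{lemma}

\begin{proof}
(a) Conjugate by a bounded truncation $\varpi$ of the weight $(1+a\kappa|n-n'|)^N$. This changes the sesquilinear form in \eqref{e.coer} by $O(a)\|\D u\|\|\D v\|$; for the term $SS^*$, use Schur's test. For small $a$, we obtain $\|\varpi\Gamma\varpi^{-1}\|\lesssim1$. This gives the bound for $\Gamma$. The bound for $F$ follows because $\kappa^2G$ is a block of $\Gamma$ and $|S\delta_{n'}|\lesssim\kappa^2\jb{\kappa(\cdot-n')}^{-N'}$ for every $N'$.

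(b) Note that $G^*$ is the same operator at $\bar\lambda$. For $u=Gf$ we have $\|\D u\|\lesssim\kappa^{-1}\|f\|$ and $\|Lu\|\lesssim\|f\|$. Lemma~\ref{l.reg} with $r=\kappa^{-1}$ gives $|\D u(n)|\la\|f\|$.

Next, let $r\le\kappa^{-1}$ and $u=G\D^*f$, where $f$ vanishes on $B_{r+R}(n)$. Then $\|\D u\|\lesssim\|f\|$ and $\|Lu\|_{B_r(n)}\lesssim\kappa^2\|u\|\lesssim\kappa\|f\|$. Thus $|\Gamma f(n)|\la r^{-1}\|f\|$.

Now let $f$ be a unit vector supported in the cell $n'$, and let $u=G\D^*f$. The duals of the two bounds above are
$$
\|u\|\la1,\qquad\|\D u\|_{\Z^2\setminus B_{r+R}(n')}\la r^{-1}.
$$
Apply Lemma~\ref{l.reg} at a distant cell $n$, with $r=\min(|n-n'|/10,\kappa^{-1})$. Since $\|Lu\|_{B_r(n)}\lesssim\kappa^2\|u\|$, we find $\gamma(n)\la\jb n^{-2}+\kappa^2$. Use this for $|n|\le\kappa^{-1-\delta}$, and use (a) for the remaining $n$.
\end{proof}

\section{The Fourier Coefficients of the Green Function}

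For $m\in\Z^2$, let $\kappa\zeta_m$ be the representative of $2\pi\alpha m$ in $[-\pi,\pi)^2$. Put
$$
w(y)=\frac1{\jb y}\sum_{i=1}^I\frac1{\jb{y\cdot v_i}},\qquad W(m)=w(\kappa m).
$$
Let $\mathbf e_k(n)=e^{ik\cdot n}$. By covariance,
$$
(\kappa^2G_\theta S\mathbf e_k)(n,j)=e^{ik\cdot n}X_{k,j}(\theta+\alpha n)
$$
for some function $X_k:\T^2\to\C^J$. It vanishes unless $|k|<2\kappa$.

\begin{lemma}\label{l.decay}
Uniformly in $k$ and $\lambda$,
$$
|\widehat X_k(m)|\la\frac{w(m)}{1+|\zeta_m|},\qquad|\widehat X_{k,j}(0)-\widehat X_{k,1}(0)|\la\kappa.
$$
\end{lemma}

\begin{proof}
Let $f$ be a bounded sequence that does not depend on $\theta$, and let $Y(\theta)=(\Gamma_\theta f)(0)$. We will show that
\begin{equation}\label{e.Y}
|\widehat Y(m)|\la w(m)\|f\|_\infty.
\end{equation}
This suffices. Indeed, for $f=(0,S\mathbf e_k)$, the second component of $Y$ is $X_k$, and the first is $\kappa^{-1}\nabla(\kappa^2GS\mathbf e_k)(0)$. The edges $(j,j,h)$ with $|h|=1$ give $|(e^{i(k+\kappa\zeta_m)\cdot h}-1)\widehat X_k(m)|\la\kappa w(m)$. The edges $(1,j,0)$ give the second assertion.

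Normalize $\|f\|_\infty=1$. The case $m=0$ of \eqref{e.Y} follows from Lemma~\ref{l.kernel}, so let $m\neq0$. Write $L-\kappa^2\lambda\mu=\D^*M\D$, where $M$ acts in the cell $n$ as the polygonal matrix $M(\theta+\alpha n)=\operatorname{diag}(c,-\lambda\mu)$. The resolvent identity reads
\begin{equation}\label{e.res}
\Gamma_{\theta'}-\Gamma_\theta=-\Gamma_{\theta'}(M_{\theta'}-M_\theta)\Gamma_\theta.
\end{equation}
Put $a_n(\theta)=\Gamma_\theta(0,n)$ and $b_n(\theta)=(\Gamma_\theta f)(n)$. Then $|a_n|\le\gamma(n)$ and $|b_n|\le\|\gamma\|_1$. If $\Delta$ is the set of cells in which $M_\theta$ and $M_{\theta'}$ differ, \eqref{e.res} gives
\begin{equation}\label{e.ab}
\begin{aligned}
|a_n(\theta')-a_n(\theta)|&\lesssim\sum_{n'\in\Delta}\gamma(n')\gamma(n-n'),\\
|b_n(\theta')-b_n(\theta)|&\lesssim\|\gamma\|_1\sum_{n'\in\Delta}\gamma(n'-n).
\end{aligned}
\end{equation}

Fix two independent vectors, neither of them parallel to any $v_i$. One of them, say $v$, satisfies $|m\cdot v|\gtrsim|m|$. By \eqref{e.ab}, $a_n$ and $b_n$ have one-sided limits $a_n^\pm$ and $b_n^\pm$ at every point, as it is approached through regular phases in the direction $v$. These limits obey the same estimates. By \eqref{e.res},
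$$
Y(\theta+\tau v)-Y(\theta)=-\sum_na_n(\theta+\tau v)\big[M(\theta+\alpha n+\tau v)-M(\theta+\alpha n)\big]b_n(\theta).
$$
The bracket is the sum of the jumps of $M$ across the sides met by the segment from $\theta+\alpha n$ to $\theta+\alpha n+\tau v$. Multiply by $\tau^{-1}e^{-2\pi im\cdot\theta}$, integrate, and let $\tau\downarrow0$. Dominated convergence yields
\begin{equation}\label{e.sides}
2\pi i(m\cdot v)\widehat Y(m)=\sum_n\sum_\ell\int_{\ell-\alpha n}a_n^+\,C_\ell\,b_n^-\,e^{-2\pi im\cdot\theta}\,|d\theta|.
\end{equation}
Here $\ell$ runs through the sides, subdivided so that the jump of $M$ is constant on each, and the $C_\ell$ are bounded constant matrices.

As $\theta$ runs along the segment $\ell-\alpha n$, the one-sided limits of $M(\theta+\alpha n')$ change only $O(1)$ times, uniformly in $n$ and $n'$. By \eqref{e.ab}, the supremum plus the total variation of $a_n^+C_\ell b_n^-$ on this segment is therefore
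$$
\lesssim(1+\|\gamma\|_1)^2\big(\gamma(n)+(\gamma*\gamma)(n)\big).
$$
If $\ell$ is parallel to $v_i$, integration by parts bounds the integral in \eqref{e.sides} by this quantity times $\jb{m\cdot v_i}^{-1}$. Summing over $n$ and using Lemma~\ref{l.kernel}(b), we obtain \eqref{e.Y}.
\end{proof}

The operator $F_\theta$ maps $e^{i\kappa\xi\cdot n}\Phi(\theta+\alpha n)$ to $e^{i\kappa\xi\cdot n}(\bF\Phi)(\theta+\alpha n)$, where
$$
(\bF(\xi,\lambda)\Phi)(\theta)=\sum_nF_\theta(0,n)e^{i\kappa\xi\cdot n}\Phi(\theta+\alpha n).
$$
We identify $L^2(\T^2)$ with $\ell^2(\Z^2)$ by Fourier series. For $|\xi|\le1$, the matrix entries are
\begin{equation}\label{e.entries}
\bF_{m,m'}=s(\xi+\zeta_m)\,\widehat X_{\kappa(\xi+\zeta_{m'}),1}(m-m').
\end{equation}
They vanish unless $|\xi+\zeta_m|<2$ and $|\xi+\zeta_{m'}|<2$. The diagonal entries are $f(\xi+\zeta_m,\lambda)$, where $f(\xi,\lambda)=\bF_{0,0}(\xi,\lambda)$. For real $\lambda$, the operator $\bF$ is self-adjoint. By Lemma~\ref{l.kernel}(a) and Cauchy's estimate, all derivatives of $\bF$ in $(\xi,\lambda)$ are bounded in operator norm for $|\lambda|\le\lambda_*/2$, uniformly in $\kappa$.

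\begin{lemma}\label{l.diag}
As $\kappa\to0$, the function $f$ converges to $s^2/(Q-\lambda\bar\mu+s^2)$, together with all derivatives, uniformly for bounded $\xi$ and $|\lambda|\le\lambda_*/2$.
\end{lemma}

\begin{proof}
In view of the derivative bounds, it suffices to prove pointwise convergence. Apply Lemma~\ref{l.hom} to $u=GS\delta_0$, with $r=\kappa^{-1}$, $\Omega=\R^2$, and arbitrary phases. Every limit $U\in H^1(\R^2)$ solves
$$
-\operatorname{div}A\nabla U-\lambda\bar\mu U+s(-i\nabla)^2U=\check s.
$$
Hence $\widehat U=s/(Q-\lambda\bar\mu+s^2)$. Moreover, $\kappa^{-2}F(n,0)=(S^*u)(n)$ tends to $(s(-i\nabla)U)(y)$ when $\kappa n\to y$. By Lemma~\ref{l.kernel}(a), $\sum_nF_\theta(n,0)e^{-i\kappa\xi\cdot n}$ therefore converges to $s(\xi)\widehat U(\xi)$, uniformly in $\theta$. The integral of this sum over $\theta$ is $f$.
\end{proof}

We now collect the arithmetic estimates. Let
$$
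\Lambda=\kappa^{-40},\qquad\cZ=\{m:0<|m|\le\Lambda,\ |\zeta_m|\le4\}.
$$
The lines $\{\zeta:v_i^*\cdot\zeta=0\}$ will be called the \emph{axes}. Let $\cZ'$ be the set of $m\in\cZ$ for which $\zeta_m$ lies on no axis. Note that $\zeta_{m+m'}=\zeta_m+\zeta_{m'}$ for $m,m'\in\cZ$.

\begin{lemma}\label{l.count}
{\rm (a)} We have $w\lesssim\kappa W$ on $\cZ$ and $w\lesssim\kappa^2W$ on $\cZ'$. For $0<\rho\le4$,
$$
\sum_{m\in\cZ,\,|\zeta_m|\le\rho}W(m)\la\rho,\qquad\sum_{m\in\cZ',\,|\zeta_m|\le\rho}W(m)\la\rho^2.
$$
Moreover,
$$
\sum_{\cZ}\frac{W(m)}{|\zeta_m|}\la1,\qquad\sum_{0<|m|\le\Lambda}\frac{w(m)}{|\zeta_m|}\la\kappa,\qquad\sum_{\cZ'}\frac{w(m)}{|\zeta_m|}\la\kappa^2.
$$

{\rm (b)} We have
$$
\sum_{m,m'\in\cZ,\ m+m'\ne0}\frac{w(m)w(m')}{|\zeta_m||\zeta_{m+m'}|}\la\kappa^2.
$$

{\rm (c)} For $|m|\le3\Lambda$, we have $\sum_{m'\in\cZ}w(m')W(m-m')\la\kappa W(m)$.

{\rm (d)} Let $0<\eta<1$, and let $Y\subset\{|m|\le3\Lambda\}$ satisfy $W(m-m')<\eta$ for all distinct $m,m'\in Y$. Then $\sum_{m\in Y}\min(\eta,W(m))\la\eta$.
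\end{lemma}

\begin{proof}
Let $d\gtrsim1$, and let $Y\subset\{d\le|y|\le\Lambda\}$ be $d$-separated. Tile the plane by squares of side $d$ aligned with $v_i$. Each square contains $O(1)$ points of $Y$, and summation over the squares gives
\begin{equation}\label{e.sep}
\sum_Yw\la d^{-1}.
\end{equation}
If in addition $|y\cdot v_i|\gtrsim d$ for all $i$ and all $y\in Y$, the same summation gives $d^{-2}$.

(a) By \eqref{e.norm}, $|\zeta_m|\gtrsim(\kappa|m|)^{-1}$ for $m\ne0$. Thus the indices $m$ with $\zeta_m$ in a given disc of radius $\rho$ are at mutual distance $\gtrsim(\kappa\rho)^{-1}$. Next, let $m\in\cZ'$ and $y=\kappa\zeta_m/2\pi\in\alpha m+\Z^2$. The number $v_i^*\cdot y$ is nonzero, and its conjugate is $(\alpha^*-\alpha)\,v_i\cdot m+v_i\cdot y$. So \eqref{e.norm} gives $|v_i\cdot m|\gtrsim(\kappa|\zeta_m|)^{-1}$ for every $i$. These facts imply the pointwise bounds. The sums are estimated by applying \eqref{e.sep} and its refinement to the points $m$ or $\kappa m$, and summing over dyadic $\rho$.

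(b) The terms with $|\zeta_{m+m'}|\ge|\zeta_{m'}|/2$ are covered by (a). In the remaining terms $|\zeta_m|\asymp|\zeta_{m'}|$, so by symmetry we may assume $|m'|\ge|m|$. Fix $m$. The indices $m'$ with $|\zeta_{m+m'}|\le\rho$ are at mutual distance $\gtrsim(\kappa\rho)^{-1}$, and they satisfy $|m'|\ge|m+m'|/2\gtrsim(\kappa\rho)^{-1}$. By \eqref{e.sep}, $\sum_{m'}w(m')/|\zeta_{m+m'}|\la\kappa$. Now sum over $m$.

(c) The points $\kappa m'$ are uniformly separated, and $w$ changes by at most a constant factor over unit distances. By (a), it suffices to show that $\int w(y')w(y-y')\,dy'\la w(y)$, where $y=\kappa m$ and both arguments are $O(\Lambda)$. By symmetry, we may restrict to $|y-y'|\ge|y|/2$. We then need
$$
\int\frac{dy'}{\jb{y'}\jb{y'\cdot v_i}\jb{(y-y')\cdot v_j}}\la\frac1{\jb{y\cdot v_j}}.
$$
We have $\jb{y'}\jb{y'\cdot v_i}\gtrsim\jb{y'\cdot v_j}\jb{y'\cdot v}$, where $v=v_i$ if $i\ne j$ and $v=v_j^\perp$ otherwise. In the coordinates $y'\cdot v_j$ and $y'\cdot v$, the integral factors, and the bound follows.

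(d) Fix $i$ and dyadic numbers $D_2\lesssim D_1$. The points $y=\kappa m$ with $\jb y\asymp D_1$ and $\jb{y\cdot v_i}\asymp D_2$ lie in a rectangle of size $O(D_1)\times O(D_2)$. It can be covered by $O(1+\eta D_1D_2)$ rectangles within which all differences $y-y'$ satisfy $w(y-y')\ge\eta$. For this, use rectangles of area $c/\eta$ whose side along $v_i$ has length $\min(D_2,(c/\eta)^{1/2})$. Each of them contains at most one point of $\kappa Y$. Hence these points contribute
$$
\lesssim(1+\eta D_1D_2)\min\big(\eta,(D_1D_2)^{-1}\big)\lesssim\eta
$$
to the part of the sum that belongs to $i$. There are $O(\log^2\kappa)$ choices of $D_1$ and $D_2$.
\end{proof}

\section{Approximate Bloch Waves}

Fix a closed disc $\cB\subset\R^2$ on which $0<Q<\bar\mu\lambda_*/4$. We choose it so that $\xi\cdot Au\ne0$ on $\cB$ whenever $u$ is a unit vector along an axis or $u=(1,0)$. In particular, $|\xi|<\frac12$ on $\cB$. From now on $\lambda$ is real.

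By Lemma~\ref{l.diag}, $1/f-1$ converges smoothly to $Q-\lambda\bar\mu$ for $|\xi|\le1$. Interpolating between these two functions with a fixed cutoff, we obtain a function $E(\xi,\lambda)$ that equals $1/f-1$ for $|\xi|\le\frac12$ and $Q-\lambda\bar\mu$ for $|\xi|\ge1$. It converges smoothly to $Q-\lambda\bar\mu$. Since $1-f\gtrsim1$ for $\frac12\le|\xi|\le2$, we have
\begin{equation}\label{e.fE}
|1-f|\gtrsim|E|\qquad(|\xi|\le2).
\end{equation}
For $\xi\in\cB$, let $\lambda_0(\xi)$ be the solution of $f(\xi,\lambda)=1$. Then $\lambda_0$ converges smoothly to $Q/\bar\mu$.

Let $\bF^\flat$ be obtained from $\bF$ by deleting the entries with $|m-m'|>\Lambda$. Its off-diagonal entries vanish unless $m-m'\in\cZ$. By \eqref{e.entries}, Lemma~\ref{l.decay}, and Cauchy's estimate, these entries and their $\lambda$-derivatives are $\la w(m-m')$. Thus the off-diagonal part and its $\lambda$-derivative have norm $\la\kappa$ on $\ell^1$. Since $\sum_{|m|>\Lambda}w(m)^2\lesssim\Lambda^{-1}$, we also have
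\begin{equation}\label{e.tail}
\|(\bF-\bF^\flat)\varphi\|_2\la\kappa^{20}\|\varphi\|_1.
\end{equation}

\begin{prop}\label{p.bloch}
Fix $0<\eps<\frac1{100}$. For small $\kappa$ there are a measurable set $\cK\subset\cB$, a real function $\lambda=\lambda_0+b$ on $\cB$, and vectors $\varphi_\xi$, $\xi\in\cK$, supported in $\{|m|\le2\Lambda\}$ and continuous in $\xi$, with the following properties.

{\rm (a)} $|\cB\setminus\cK|\la\kappa^\eps$. The Lipschitz constant of $b$ is $O(\kappa^{1-\eps})$, and $|b|\la\kappa^{2-\eps}$ on $\cK$.

{\rm (b)} $\varphi_\xi(0)=1$, $\|\varphi_\xi-\delta_0\|_1\le2\kappa^{1-\eps}$, and $\sum_{m\ne0}\|\varphi_\cdot(m)\|_{L^2(\cK)}\la\kappa^{\eps/2}$.

{\rm (c)} The vector $r_\xi=(1-\bF^\flat(\xi,\lambda(\xi)))\varphi_\xi$ satisfies $\|r_\xi\|_1\la\kappa^{3-2\eps}$ and $|r_\xi(m)|\la W(m)$.

{\rm (d)} If $m\ne0$, both $\xi$ and $\xi+\zeta_m$ lie in $\cK$, and $|\lambda(\xi+\zeta_m)-\lambda(\xi)|\le\kappa^{3-5\eps}$, then $W(m)<\kappa^{3-6\eps}$.
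\end{prop}

\begin{proof}
\emph{Step 1: The ansatz.} Write $1-\bF^\flat(\xi,\lambda_0(\xi))=d-B$, where $d$ is diagonal and $B$ is off-diagonal. Then $d$ is real and $d_0=0$. Let $\sigma_1=\kappa^{2-\eps}$ and $\sigma_2=\kappa^{1-\eps}$. Put $\varphi_1(0)=\varphi_2(0)=0$ and, for $m\ne0$,
$$
\varphi_1(m)=\frac{(B\delta_0)(m)}{d_m+i\sigma_1},\qquad\varphi_2(m)=\frac{(B\varphi_1)(m)}{d_m+i\sigma_2}.
$$
For $\varphi=\delta_0+\varphi_1+\varphi_2$ and $\Sigma=(B\varphi_1)(0)$, we have
\begin{equation}\label{e.RS}
(d-B)\varphi=-\Sigma\delta_0-i\sigma_1\varphi_1-i\sigma_2\varphi_2-B\varphi_2,\qquad\operatorname{Im}\Sigma=-\sigma_1\|\varphi_1\|_2^2.
\end{equation}

\emph{Step 2: The small denominators.} We claim that
\begin{equation}\label{e.mean}
\int_\cB\|\varphi_1\|_1\,d\xi\la\kappa,\qquad\int_\cB\|\varphi_2\|_1\,d\xi\la\kappa^2.
\end{equation}
Put $D_m(\xi)=E(\xi+\zeta_m,\lambda_0(\xi))$, so that $D_0=0$. By \eqref{e.fE}, $|d_m|\gtrsim|D_m|$ for all indices that occur. The smooth convergence of $E$ and $\lambda_0$ gives, uniformly as $\kappa\to0$,
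\begin{equation}\label{e.grad}
\nabla(D_m-D_{m'})=2A(\zeta_m-\zeta_{m'})+o(|\zeta_m-\zeta_{m'}|).
\end{equation}
Hence, for $m\ne0$ and $\sigma\in\{\sigma_1,\sigma_2\}$,
\begin{equation}\label{e.one}
\int_\cB\frac{d\xi}{|D_m|+\sigma}\la\frac1{|\zeta_m|},\qquad\int_\cB\frac{d\xi}{(|D_m|+\sigma)^2}\lesssim\frac1{\sigma|\zeta_m|}.
\end{equation}
The first bound in \eqref{e.mean} now follows from Lemma~\ref{l.count}(a). For the second, we have to sum $w(m)w(m')I(m,m')$ over $m,m'\in\cZ$ with $m+m'\ne0$, where
$$
I(m,m')=\int_\cB\frac{d\xi}{(|D_m|+\sigma_1)(|D_{m+m'}|+\sigma_2)}.
$$
We always have $I\la(\kappa|\zeta_m|)^{-1}$. So the terms with $m\in\cZ'$ or $m'\in\cZ'$ contribute $\la\kappa^{-1}\kappa^3$. By Lemma~\ref{l.count}(a) and (b), it remains to prove that
\begin{equation}\label{e.two}
I(m,m')\la\frac1{|\zeta_m||\zeta_{m'}|}+\frac1{|\zeta_m||\zeta_{m+m'}|}
\end{equation}
when $\zeta_m$ and $\zeta_{m'}$ both lie on axes.

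Suppose first that the axes are different. By \eqref{e.grad}, the map
$$
\xi\mapsto\big(D_m/|\zeta_m|,\ (D_{m+m'}-D_m)/|\zeta_{m'}|\big)
$$
has derivative close to one of finitely many invertible matrices. It is therefore uniformly bi-Lipschitz on $\cB$. Changing variables bounds $I$ by the first term in \eqref{e.two}.

Suppose now that $\zeta_m=au$ and $\zeta_{m+m'}=a'u$, with $u$ a unit vector along an axis. The function $h(a)=E(\xi+au,\lambda_0(\xi))$ satisfies $h(0)=0$ and $h''\asymp1$. By the choice of $\cB$, it also satisfies $|h'(0)|\gtrsim1$. Thus $h(a)/a$ has derivative $\asymp1$, and its modulus is $\gtrsim1$ for $|a|\le c$, with $c>0$ fixed. It follows that
$$
\max\Big(\frac{|D_m|}{|a|},\frac{|D_{m+m'}|}{|a'|}\Big)\gtrsim\Delta:=
\begin{cases}1&\text{if }\min(|a|,|a'|)\le c,\\|a-a'|&\text{otherwise.}\end{cases}
$$
Bound one denominator in this way and integrate the other by \eqref{e.one}. This gives $I\la(\Delta|a||a'|)^{-1}$, which implies \eqref{e.two} in both cases.

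Let $\cK_0$ be the set of $\xi$ with $\|\varphi_1\|_1\le\kappa^{1-\eps}$ and $\|\varphi_2\|_1\le\kappa^{2-\eps}$. By \eqref{e.mean}, $|\cB\setminus\cK_0|\la\kappa^\eps$. The second bound in \eqref{e.one} gives
$$
\sum_m\|\varphi_1(m)\|_{L^2(\cB)}\la\kappa\sigma_1^{-1/2}=\kappa^{\eps/2}.
$$
The corresponding sum for $\varphi_2$ is $\la\kappa\sigma_2^{-1}\kappa^{\eps/2}$. Thus (b) holds on $\cK_0$.

\emph{Step 3: The energy.} On $\cK_0$ we have $|\Sigma|\la\kappa^{2-\eps}$. Since $\partial_\lambda f\asymp1$, there is $\hat\lambda(\xi)=\lambda_0(\xi)+\hat b(\xi)$ such that
$$
1-f(\xi,\hat\lambda)=\operatorname{Re}\Sigma,\qquad|\hat b|\la\kappa^{2-\eps}.
$$
Let $|\lambda-\hat\lambda|\la\kappa^{3-2\eps}$. Then $(\bF^\flat(\xi,\lambda_0)-\bF^\flat(\xi,\lambda))\varphi$ equals $(\operatorname{Re}\Sigma)\delta_0$ up to an error $\la\kappa^{3-2\eps}$ in $\ell^1$. Adding \eqref{e.RS}, we obtain
\begin{equation}\label{e.resid}
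\|(1-\bF^\flat(\xi,\lambda))\varphi\|_1\la\kappa^{3-2\eps}.
\end{equation}
Lemma~\ref{l.count}(c) gives the pointwise bounds
$$
|\varphi_1|\la\frac{\kappa W}{\sigma_1},\qquad|\varphi_2|\la\frac{\kappa^2W}{\sigma_1\sigma_2},\qquad|B\varphi_2|\la\frac{\kappa^3W}{\sigma_1\sigma_2}.
$$
Hence the vector in \eqref{e.RS} is pointwise $\la W$. The same is true of the change caused by replacing $\lambda_0$ with $\lambda$, since $|\lambda-\lambda_0|\la\sigma_1$. So (c) holds for any such $\lambda$.

Now take $\xi,\xi'\in\cK_0$, and use primes for the quantities at $(\xi',\hat\lambda(\xi'))$. By self-adjointness, \eqref{e.tail}, and \eqref{e.resid}, we have $|\langle(\bF-\bF')\varphi,\varphi'\rangle|\la\kappa^{3-2\eps}$. Since $\bF$ is uniformly Lipschitz and $\varphi,\varphi'=\delta_0+O(\kappa^{1-\eps})$, it follows that
$$
|f-f'|\le C\kappa^{1-\eps}\big(|\xi-\xi'|+|\hat b-\hat b'|\big)+\omega,\qquad\omega\la\kappa^{3-2\eps}.
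$$
We can write $f-1=\hat b\,q(\xi,\hat\lambda)$, where $q\asymp1$ is uniformly Lipschitz. Consequently,
$$
|\hat b-\hat b'|\le C'\kappa^{1-\eps}|\xi-\xi'|+C'\omega.
$$
Define $b(\xi)=\inf_{\xi'\in\cK_0}\big(\hat b(\xi')+C'\kappa^{1-\eps}|\xi-\xi'|\big)$ for $\xi\in\cB$. This function has the required Lipschitz constant, and $|b-\hat b|\le C'\omega$ on $\cK_0$. Thus (a)--(c) hold with $\cK_0$ in place of $\cK$.

\emph{Step 4: Removal of resonant pairs.} Put $\tau=\kappa^{3-5\eps}$ and $\eta=\kappa^{3-6\eps}$. For $m\ne0$ with $W(m)\ge\eta$, let
$$
\mathcal R_m=\{\xi\in\cB\cap(\cB-\zeta_m):|\lambda(\xi+\zeta_m)-\lambda(\xi)|\le\tau\}.
$$
This set is empty unless $m\in\cZ$. Let $\rho=C_0\kappa^{1-\eps}$, with $C_0$ large.

If $|\zeta_m|\ge\rho$, then $\lambda(\xi+\zeta_m)-\lambda(\xi)$ increases in the direction $\zeta_m$ at a rate $\gtrsim|\zeta_m|$. Hence $|\mathcal R_m|\lesssim\tau/|\zeta_m|$. If $|\zeta_m|<\rho$, then on $\mathcal R_m$ the derivative of $\lambda_0$ in the direction $\zeta_m$ is $O(\rho+\tau/|\zeta_m|)$. Hence $|\mathcal R_m|\lesssim\rho+\tau/|\zeta_m|$. When $\zeta_m$ lies on an axis, this derivative is bounded away from zero, and so the term $\rho$ can be dropped. By Lemma~\ref{l.count}(a),
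$$
\sum_m|\mathcal R_m|\lesssim\frac1\eta\Big(\tau\sum_{\cZ}\frac{W(m)}{|\zeta_m|}+\rho\sum_{m\in\cZ',\,|\zeta_m|\le\rho}W(m)\Big)\la\frac{\tau+\rho^3}\eta\lesssim\kappa^\eps.
$$
The set $\cK=\cK_0\setminus\bigcup_m\mathcal R_m$ has all the required properties.
\end{proof}

For $\xi\in\cK$, we take $\lambda=\lambda(\xi)$ in the definition of $X$ and put
$$
\Psi_\xi(\theta)=\sum_m\varphi_\xi(m)\,e^{2\pi im\cdot\theta}X_{\kappa(\xi+\zeta_m)}(\theta).
$$
By \eqref{e.BS}, the bounded function $\psi_\xi(n,\cdot)=e^{i\kappa\xi\cdot n}\Psi_\xi(\theta+\alpha n)$ satisfies
\begin{equation}\label{e.quasi}
(H_\theta-\kappa^2\lambda(\xi))\psi_\xi=e^{i\kappa\xi\cdot n}P_\xi(\theta+\alpha n)\qquad\text{on }V_\theta.
\end{equation}
Here $P_\xi$ is supported in the component $j=1$, and its Fourier coefficients are $\kappa^2s(\xi+\zeta_m)\,((1-\bF)\varphi_\xi)(m)$.

\section{Superdiffusive Transport and the Dimension of the Spectrum}

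In this section we prove Theorem~\ref{t.general}.

\begin{proof}[Proof of the transport bound]
Fix $\eps$ as in Proposition~\ref{p.bloch}. Given a large $t$, define $\kappa$ and $\ell$ by
$$
t=\kappa^{-5+5\eps},\qquad\ell=\kappa^{1+\eps}t=\kappa^{-4+6\eps}.
$$
After shifting the phase, we may assume that $x$ lies in the cell $0$. We will show that
\begin{equation}\label{e.goal}
\|\one_{|n|>\ell}\,e^{-itH_\theta}\delta_x\|\gtrsim\kappa.
\end{equation}
Since $\eps$ can be taken arbitrarily small, this implies \eqref{e.main}.

Fix a smooth function $g\ge0$, supported in the interior of $\cB$, with $\int g=1$. Define the free wave packet
$$
z_{t'}(n,j)=\kappa\int_\cB g(\xi)\,e^{i\kappa\xi\cdot n-it'\kappa^2\lambda(\xi)}\,d\xi.
$$
Its norm is $\asymp1$. For a family of functions $\Phi_\xi:\T^2\to\C^J$, define similarly
$$
[\Phi]_{t'}(n,\cdot)=\kappa\int_\cK g(\xi)\,e^{i\kappa\xi\cdot n-it'\kappa^2\lambda(\xi)}\,\Phi_\xi(\theta+\alpha n)\,d\xi.
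$$
Plancherel's theorem gives two estimates:
\begin{equation}\label{e.planch}
\|[\Phi]_{t'}\|\lesssim\sum_m\|\widehat\Phi_\cdot(m)\|_{L^2(\cK)},\qquad\int\|[\Phi]_{t'}\|^2\,d\theta\lesssim\sup_\xi\|\Phi_\xi\|_{L^2}^2.
\end{equation}
The first one holds for every $\theta$ if the $\Phi_\xi$ are trigonometric polynomials of bounded degree.

\emph{Step 1: The main terms.} Write $\Psi=\Psi^\flat+\Psi^\sharp$, where $\Psi^\flat$ is obtained by keeping only the Fourier modes $|m|\le\Lambda$ of each $X_k$. Write $P=P^\flat+P^\sharp$, where $P^\flat$ is obtained by replacing $\bF$ with $\bF^\flat$.

By Lemmas~\ref{l.decay} and \ref{l.count}(a), $\sum_{0<|m|\le\Lambda}\sup_{k,\lambda}|\widehat X_k(m)|\la\kappa$. Moreover, every component of $\widehat X_{\kappa\xi}(0)$ differs from $f(\xi,\lambda(\xi))$, and hence from $1$, by $\la\kappa$. Proposition~\ref{p.bloch}(a) and (b), together with \eqref{e.planch}, now give
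\begin{equation}\label{e.close}
\|[\Psi^\flat]_{t'}-z_{t'}\|\la\kappa^{\eps/2}\qquad\text{for all }\theta\text{ and }t'.
\end{equation}

Next, Plancherel's theorem gives
$$
\|[P^\flat]_{t'}\|^2\lesssim\kappa^4\int_{|\xi|<2}\Big|\sum_ma_m(\xi)\,e^{-it'\kappa^2\lambda(\xi-\zeta_m)}\Big|^2\,d\xi,
$$
where $a_m(\xi)=e^{2\pi im\cdot\theta}(\one_\cK g)(\xi-\zeta_m)\,r_{\xi-\zeta_m}(m)$. Partition $\R$ into intervals $I$ of length $(\kappa^2t)^{-1}=\kappa^{3-5\eps}$. Majorizing the indicator of $[0,t]$ by a Fej\'er kernel, we see that the average of the integrand over $t'\in[0,t]$ is
$$
\lesssim\sum_I\Big(\sum_{m:\,\lambda(\xi-\zeta_m)\in I}|a_m(\xi)|\Big)^2.
$$
By Proposition~\ref{p.bloch}(d), two distinct indices that contribute to the same inner sum satisfy $W(m-m')<\eta=\kappa^{3-6\eps}$. By Proposition~\ref{p.bloch}(c), $|a_m|\la\min(\eta,W(m))$. So Lemma~\ref{l.count}(d) shows that each inner sum is $\la\eta$. Since also $\int\sum_m|a_m|\,d\xi\la\kappa^{3-2\eps}$, we obtain, for every $\theta$,
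\begin{equation}\label{e.duh}
\int_0^t\|[P^\flat]_{t'}\|\,dt'\la t\,\big(\kappa^4\cdot\kappa^{3-6\eps}\cdot\kappa^{3-2\eps}\big)^{1/2}=\kappa^\eps.
\end{equation}

\emph{Step 2: The tails.} By Lemma~\ref{l.decay} and \eqref{e.tail}, $\|\Psi^\sharp_\xi\|_{L^2}\la\kappa^{20}$ and $\|P^\sharp_\xi\|_{L^2}\la\kappa^{22}$. By \eqref{e.planch}, the quantity
$$
\|[\Psi^\sharp]_0\|+\|[\Psi^\sharp]_t\|+\int_0^t\|[P^\sharp]_{t'}\|\,dt'
$$
therefore has integral $\la\kappa^{17}$ over $\T^2$. By Lemma~\ref{l.patch}, it is $\la\kappa^5$ at some phase $\theta'$ whose graph agrees with that of $\theta$ in all cells $|n|\le\kappa^{-6}$. The power series of the exponential shows that replacing $\theta$ by $\theta'$ changes the left-hand side of \eqref{e.goal} by $O(e^{-t})$. So we may assume $\theta=\theta'$.

We write $H=H_\theta$ and restrict all packets to $V_\theta$. By \eqref{e.quasi}, $(H-i\partial_{t'})[\Psi]_{t'}=[P]_{t'}$. Duhamel's formula, \eqref{e.close}, and \eqref{e.duh} yield
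\begin{equation}\label{e.approx}
\|e^{-itH}z_0-z_t\|\la\kappa^{\eps/2}.
\end{equation}

\emph{Step 3: The packet leaves the ball of radius $2\ell$.} Recall that $|\partial_1\lambda_0|\gtrsim1$ on $\cB$. Define $y$ in the same way as $z_t$, but with $g$ replaced by $g/(t\kappa\,\partial_1\lambda_0)$. Then $\|y\|\lesssim(t\kappa)^{-1}$. Since $b$ is Lipschitz, we may integrate by parts in $\xi_1$, and we find
$$
\|n_1y-z_t\|\lesssim\kappa^{1-\eps}+(t\kappa^2)^{-1}.
$$
Hence $\|\one_{|n|\le2\ell}\,z_t\|\lesssim\kappa^\eps$, and \eqref{e.approx} gives
\begin{equation}\label{e.inner}
\|\one_{|n|\le2\ell}\,e^{-itH}z_0\|\la\kappa^{\eps/2}.
\end{equation}

\emph{Step 4: Passage to $\delta_x$.} Let $\nu=\kappa^{1-\eps/4}$ and $\Pi=\nu^2(H+\nu^2)^{-1}$. If $\varpi>0$ is a function of the cell such that $\log\varpi$ is bounded and $c\nu$-Lipschitz, with $c$ small, then
$$
\operatorname{Re}\langle\varpi(H+\nu^2)\varpi^{-1}u,u\rangle\ge\langle Hu,u\rangle+\tfrac12\nu^2\|u\|^2.
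$$
This is the Combes--Thomas estimate. It implies $\|\one_{|n|>2\ell}\,\Pi\,\one_{|n|\le\ell}\|\lesssim e^{-c\nu\ell}$.

Apply it also to $u=\varpi(H+\nu^2)^{-1}\delta_x$, with $\varpi$ a truncation of $e^{c\nu|n|}$. The left-hand side is then at most $|u(x)|$. By \eqref{e.sob}, $|u(x)|\la(\langle Hu,u\rangle+\nu^2\|u\|^2)^{1/2}$. Therefore,
$$
\|e^{c\nu|n|}\,\Pi\delta_x\|\la\nu,\qquad\sum_{(n,j)\in V_\theta}|n|\,|\Pi\delta_x(n,j)|\la\nu^{-1}.
$$
The entries of $\Pi\delta_x$ sum to $1$, because $H$ annihilates constants. Since $z_0(n,j)=\kappa+O(\kappa^2|n|)$, we conclude that $|\langle\Pi\delta_x,z_0\rangle|\ge\kappa/2$. On the other hand, by unitarity,
\begin{align*}
|\langle\Pi\delta_x,z_0\rangle|&=|\langle\Pi e^{-itH}\delta_x,e^{-itH}z_0\rangle|\\
&\le\|\Pi\delta_x\|\,\|\one_{|n|\le2\ell}\,e^{-itH}z_0\|+C\|\one_{|n|>\ell}\,e^{-itH}\delta_x\|+Ce^{-c\nu\ell}.
\end{align*}
By \eqref{e.inner}, the first term is $\la\kappa^{1+\eps/4}$. This proves \eqref{e.goal}.
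\end{proof}

\begin{proof}[Proof of the dimension bound]
By minimality of the rotation, all regular phases have the same finite patches, and hence the same spectrum $\sigma(H)$. Let $\xi\in\cK$. The first component of $\Psi_\xi$ has mean $(\bF\varphi_\xi)(0)=1+o(1)$, while $\|P_\xi\|_{L^2}\la\kappa^{5-2\eps}$. Cut off $\psi_\xi$ to large boxes and apply the ergodic theorem to \eqref{e.quasi}. This gives
$$
\operatorname{dist}\big(\kappa^2\lambda(\xi),\sigma(H)\big)\la\kappa^{5-2\eps}.
$$
Since $\partial_1\lambda$ has a fixed sign and $|\partial_1\lambda|\gtrsim1$, the preimage under $\lambda$ of an interval of length $a$ has measure $O(a)$. As $|\cK|\gtrsim1$, at least $c\kappa^{-3+3\eps}$ intervals of length $\kappa^{5-3\eps}$ are needed to cover $\kappa^2\lambda(\cK)$. Up to a constant factor, the same is then true of $\sigma(H)$. This holds for every small $\kappa$, so the lower box counting dimension is at least $(3-3\eps)/(5-3\eps)$. Letting $\eps\to0$ completes the proof.
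\end{proof}

\end{document}
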